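\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Long loops and nematic order]{Long loops and nematic order
without reflection positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the random loop model with crosses and double bars has long
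loops on the cubic lattice in all dimensions $d\ge3$, for every loop weight
$\theta>0$, provided that the temperature is low and the proportion of double
bars is small. The same holds in two dimensions at zero temperature. It
follows that $O(\theta)$-invariant quantum spin systems break their symmetry
near the $SU(\theta)$ ferromagnet. In particular, the spin-1
bilinear-biquadratic model has a nematic phase on $\ZZ^3$ at low temperatures,
and on $\ZZ^2$ in the ground state. The proof is a Peierls argument which uses
neither reflection positivity nor correlation inequalities.
\end{abstract}

\maketitle

\section{Introduction}

The loop model studied here was introduced by Ueltschi \cite{Uel}. It contains
the interchange process of Harris \cite{Har}, T\'oth's representation of the
Heisenberg ferromagnet \cite{Toth}, and the representation of the
antiferromagnet by Aizenman and Nachtergaele \cite{AN}.

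Let $\Lambda=(\ZZ/L\ZZ)^d$ with nearest-neighbour edges, and let $\beta>0$ and
$u\in[0,1]$. Each edge carries a circle $[0,\beta)$ of times, on which
\emph{crosses} and \emph{double bars} are placed by independent Poisson
processes of intensities $u$ and $1-u$. Both are called \emph{links}, and
$\mu$ denotes the law of the set $\omega$ of all links. A particle in
$\Lambda\times[0,\beta)$ moves vertically and jumps over every link that it
meets. It keeps its vertical direction at a cross and reverses it at a double
bar. Its closed trajectories are the \emph{loops}. With $\ell(\omega)$ their
number, and $\theta>0$, the model is the probability measure
\[
\PP(d\omega)=Z^{-1}\theta^{\ell(\omega)}\mu(d\omega).
\]

Long loops are expected when $d\ge3$ and $\beta$ is large. For $\theta=1$ and
$d=3$ they are seen numerically for all $u$ \cite{BBBU}. Bj\"ornberg and
Ueltschi \cite{BU} took regular trees of large degree as a substitute for the
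lattice and located the transition there, after work of Angel \cite{Ang} and
Hammond \cite{Ham} on the case $u=1$. Models with double bars have also been
treated on trees of smaller degree \cite{HH,BELR}, on the complete graph
\cite{BKLM}, and on sparse random graphs \cite{Kli1}.

On the lattice there are two groups of results. Reflection positivity
\cite{DLS,KLS,Uel} applies when $\theta\ge2$ is an integer, $u\le\frac12$, and
$d$ is large enough in terms of $\theta$. The other results concern $u=1$,
where there are no double bars. Elboim and Sly \cite{ES} found infinite loops
for $\theta=1$ and $d\ge5$. A recent preprint of OpenAI \cite{OAI} proves
spontaneous magnetization of the Heisenberg ferromagnet ($\theta=2$) for
$d\ge3$, and Klippel \cite{Kli2} has carried this method over to $\theta=1$.

Our main result allows double bars, and it allows every $\theta$. Let
$\gamma_0$ be the loop through the origin at time $0$, and let $\diam\gamma_0$
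be the diameter of its projection on $\Lambda$. All distances are in the
supremum norm.

\begin{theorem}\label{thm loops}
Let $d\ge2$, $\theta>0$ and $\alpha>0$. There exist $\eps,\kappa>0$ and
$\beta_0,L_0<\infty$ such that, for all $u\in[1-\eps,1]$ and $L\ge L_0$,
\[
\PP(\diam\gamma_0\ge\kappa L)\ge1-\alpha
\]
in each of the following cases:
\begin{itemize}
\item[(a)] $d\ge3$ and $\beta_0\le\beta\le L$;
\item[(b)] $d=2$ and $\beta=L$.
\end{itemize}
\end{theorem}

For $\theta=1$, which is the model of \cite{BU}, the loops can be defined
directly on $\ZZ^d$. Letting $L\to\infty$ in (a), we see that the origin
belongs to an infinite loop with probability at least $1-\alpha$.

For an integer $\theta\ge2$ the model represents the quantum system on
$\bigotimes_{x\in\Lambda}\mathbb C^\theta$ with Hamiltonian
\begin{equation}\label{ham}
H_h=-\sum_{\{x,y\}}\bigl(uT_{xy}+(1-u)Q_{xy}-1\bigr)-h\sum_x\Pi_x .
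\end{equation}
Here the first sum is over edges, $T$ exchanges the two spins,
$Q=\sum_{a,b}|a,a\rangle\langle b,b|$, and $\Pi=|1\rangle\langle1|$. Write
$\langle\cdot\rangle_{L,\beta,h}$ for the Gibbs state, where $\beta=\infty$
stands for the limit $\beta\to\infty$ at fixed $L$. At $h=0$ the Hamiltonian
is $O(\theta)$-invariant, so that $\langle\Pi_0\rangle_{L,\beta,0}=1/\theta$.
This symmetry is spontaneously broken.

\begin{theorem}\label{thm quantum}
Let $d\ge2$, let $\theta\ge2$ be an integer, and let $\alpha,\eps,\beta_0$ be
as in Theorem \ref{thm loops}. For all $u\in[1-\eps,1]$,
\[
\liminf_{h\downarrow0}\,\liminf_{L\to\infty}\,
\langle\Pi_0\rangle_{L,\beta,h}\ge1-\alpha
\]
holds for $\beta=\infty$. If $d\ge3$, it also holds for all $\beta\ge\beta_0$.
\end{theorem}

The most interesting case is $\theta=3$. In the Cartesian basis for spin 1 we
have $\mathbf S_x\cdot\mathbf S_y=T_{xy}-Q_{xy}$,
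$(\mathbf S_x\cdot\mathbf S_y)^2=1+Q_{xy}$ and $\Pi_x=1-(S^1_x)^2$. Up to a
constant, $H_0$ is then the bilinear-biquadratic Hamiltonian
\[
-\sum_{\{x,y\}}\bigl(u\,\mathbf S_x\cdot\mathbf S_y
+(\mathbf S_x\cdot\mathbf S_y)^2\bigr).
\]
Theorem \ref{thm quantum} gives states with $\langle(S_x^1)^2\rangle\le\alpha$
rather than $\frac23$. They have $\langle\mathbf S_x\rangle=0$, since $H_h$ is
real and the spin matrices are imaginary. This is spin nematic order. It is
expected for all $0<u<1$; see \cite{Uel}, and \cite{HK} for numerical evidence
on the square lattice. To our knowledge it had not been proved for any
$u>\frac12$, nor in two dimensions. The theorem also covers the $SU(\theta)$
ferromagnet ($u=1$) for every $\theta$.

Theorem \ref{thm loops} follows from Proposition \ref{prop returns}, and
Theorem \ref{thm quantum} is deduced from it in Section \ref{sec quantum}.
Several ideas are taken from \cite{OAI}. We cut the loops at sparse sets of
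\emph{pins}, we reveal the loops that avoid the pins, and we use a determinant
identity to replace the remaining strands by a Markov chain. Our sparse sets
are the dyadic trees of the percolation literature; see R\'ath \cite{Rath}.

The arguments of \cite{OAI,Kli2} are closed by an induction on the pins. This
rests on a negative correlation inequality, proved there for $u=1$ and
$\theta\in\{1,2\}$, for which we have no analogue. Instead we \emph{repair}
the configuration. We add pins wherever there are too few strands, until no
such place is left near a pin. A new pin costs a bounded factor. On the other
hand, many of the new strands return to the group of pins where they started,
and in the repaired configuration each return is very unlikely. Double bars
are handled by orienting the strands at random.

Our $\eps$ is very small, and the full range of $u$ remains open. We also do
not show that the long loops have length of order $L^d$, and we say nothing
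about the critical parameter.

\section{Long loops}

Fix $d$, $\theta$ and $\alpha\le\frac12$. We prove Theorem \ref{thm loops}
with $2\alpha$ in place of $\alpha$. Put
\[
\Theta=\max(\theta,\theta^{-1}),\quad \lambda=\frac{e^{-3}}\Theta,\quad
\eta=\Bigl(\frac{\alpha\lambda}{40}\Bigr)^{20/\alpha},\quad
M=\Bigl\lceil\frac{100}{\alpha\eta}\Bigr\rceil,\quad \kappa=\frac1{2M}.
\]
Let $K$ be an integer that is large in terms of these numbers and $d$, and put
\begin{gather*}
m=\lceil K^{3/2}\rceil,\qquad \chi=(20K)^{2d},\qquad W=10K(m+1)\chi,\\
n=\lceil\exp(K^{5/4})\rceil,\qquad R=n^2,\qquad
\eps=e^{-2m},\qquad\beta_0=1000R.
\end{gather*}
What matters is that $W$ is polynomial in $K$, and that
$K\log K\ll\log R\ll m\ll K^d$. Finally, $L$ is large in terms of $K$.
Constants denoted by $C$ depend only on $d$.

\subsection{Preliminaries}

Divide each coordinate of $\Lambda$ into $N=\lfloor L/K\rfloor$ intervals of
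length $K$ or $K+1$. This divides $\Lambda$ into \emph{boxes}. Divide the time
circle into $N'=\lceil\beta W^d\rceil$ equal \emph{periods}, whose length is
between $\frac12W^{-d}$ and $W^{-d}$. A \emph{cell} is the product of a box and
a period. We label the cells by $c=(z,t)\in(\ZZ/N\ZZ)^d\times\ZZ/N'\ZZ$, and
measure their distances in this torus. The cells with a given $t$ form a
\emph{layer}. The \emph{points} of a cell are the sites of its box, taken at
the initial time of its period.

Let $B_r(c)$ be the set of cells within distance $r$ of $c$. We have
$N,N'\ge1000R$ and $N'\le N^{1.1}$, and also $N'\ge N$ if $d=2$. Hence
\begin{equation}\label{volume}
|B_r(c)|\ge C^{-1}\min(r,N)^3\ge C^{-1}r^{2.7}
\qquad\text{for }1\le r\le2N^{1.1}.
\end{equation}
This is the only place where cases (a) and (b) of Theorem \ref{thm loops} are
distinguished.

The \emph{surroundings} of a cell consist of the edges with an endpoint within
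distance $W$ of its box, during its period. Their total Poisson intensity is
at most $C$. A \emph{flaw} of the cell is either one double bar, or a set of
$m+1$ links, in its surroundings. A cell without flaws is \emph{calm}.

Let $\rho_k=2^{10k}W$, and let $k_*$ be the largest $k$ with
$\rho_k\le\sqrt N$. A $0$-\emph{tree} with root $z\in(\ZZ/N\ZZ)^d$ is the set
$\{z\}$. For $1\le k\le k_*$, a $k$-tree with root $z$ is the union of two
$(k-1)$-trees with roots $z$ and $z'$, where $z'$ is at distance exactly
$\rho_k$ from $z$. We also view a tree as a set of cells, by placing it in a
layer. It is \emph{near} the cell $c$ if its root is within distance
$R\rho_k^A$ of $c$, where $A=10(d+1)$. A \emph{test set near $c$} is a subset
of a tree near $c$ that contains at least a quarter of the cells of that tree.

A set is $*$-connected if it is connected by steps of length one in the
supremum norm. The words \emph{adjacent} and \emph{path} refer to
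nearest-neighbour steps.

\begin{lemma}\label{lem trees}\hfill
\begin{itemize}
\item[(a)] A $k$-tree has $2^k$ elements. They lie within distance $2\rho_k$
of the root, and at mutual distances at least $3W$. A ball of radius $r\ge1$
contains at most $Cr^{1/10}$ of them.
\item[(b)] A $*$-connected set of diameter at least $2\rho_k$ contains a
$k$-tree rooted at any given one of its elements.
\item[(c)] Let $a_k(c)$ be the number of pairs formed by a $k$-tree near $c$
and a subset of it. Then $\sum_ka_k(c)\,e^{-m2^k/4}\le e^{-m/5}$.
\end{itemize}
\end{lemma}

\begin{proof}
A $k$-tree lies within distance $\rho_1+\dots+\rho_k\le2\rho_k$ of its root.
So the $j$-trees from which it is built are at mutual distances at least
$\rho_{j+1}/2$. If $j$ is minimal with $\rho_{j+1}>4r$, a ball of radius $r$
meets only one of them. This gives (a).

In (b), every element of the set is at distance at least $\rho_k$ from some
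other element, and hence at distance exactly $\rho_k$ from some element. The
claim follows by induction on $k$.

The number $b_k$ of $k$-trees with a given root satisfies
$b_k\le(3\rho_k)^db_{k-1}^2$, so $b_k\le W^{C2^k}$. Thus
$a_k(c)\le(3R\rho_k^A)^{d+1}b_k2^{2^k}\le R^{C2^k}$, and (c) follows since
$\log R\ll m$.
\end{proof}

A \emph{group} is the set of all points of some cells that belong to one tree.
In particular, the points of a group have a common time. Fix $M$ trees with
$k=k_*$ in layer $0$, whose roots are evenly spaced along a coordinate axis.
Their points form the $M$ \emph{initial groups}. These are at mutual distances
at least $\kappa L$ in $\Lambda$, and we let $S_0$ be their union.

A \emph{pin system} $\cS$ is a family of disjoint groups that includes the
initial ones. Its union is denoted by $S$. The elements of $S$ are the
\emph{pins}, and their cells are \emph{pinned}. Note that
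\begin{equation}\label{small groups}
|G|\le(K+1)^d2^{k_*}\le2|S|/M\qquad\text{for all }G\in\cS.
\end{equation}

Cut the loops at the pins, so that each pin gives an upper and a lower
\emph{end}. We obtain some \emph{unpinned loops}, and $|S|$ \emph{strands} that
each join two ends. A strand is \emph{returning} if both of its ends belong to
the same group. We say that a point lies on a strand if the vertical piece
just above the point does.

We call $\omega$ \emph{settled} for $\cS$ if every test set $\cT$ near a pinned
cell has the following two properties.
\begin{itemize}
\item[(S1)] Some cell of $\cT$ is calm.
\item[(S2)] The number of strands on which the points of $\cT$ lie is at least
one eighth of the number of these points.
\end{itemize}

\subsection{Occurrence of long loops}

Let $\cG_\cS$ be the event that $\omega$ is settled for $\cS$ and has at least
$\frac\alpha2|S|$ returning strands. Our main estimate is the following.

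\begin{proposition}\label{prop returns}
For every pin system $\cS$ we have $\PP(\cG_\cS)\le e^{-3|S|}$.
\end{proposition}

We first explain why it implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm loops}]
Let $\cA$ be the event that at least $\alpha|S_0|$ points of $S_0$ belong to
loops of diameter less than $\kappa L$. By translation invariance,
$\PP(\diam\gamma_0<\kappa L)\le\alpha+\PP(\cA)$. Since $|S_0|\ge K^d$, it is
enough to show that
\begin{equation}\label{PA}
\PP(\cA)\le2e^{-|S_0|}.
\end{equation}

\emph{The repair.}
Let $\omega\in\cA$, and start with the initial groups. A loop of diameter less
than $\kappa L$ meets at most one of them, so there are at least $\alpha|S_0|$
returning strands. As long as the current configuration is not settled for the
current pin system, choose a test set $\cT$ that shows this, and proceed as
follows.

If (S1) fails, delete one flaw of each cell of $\cT$. These flaws are disjoint
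by Lemma \ref{lem trees}(a), and we call their union a \emph{bundle} of $\cT$.
Each deleted link destroys at most two returning strands.

Otherwise (S2) fails. Let $T$ be the set of points of $\cT$, and add
$G=T\setminus S$ as a new group. Let $q<|T|/8$ be the number of strands on
which the points of $T$ lay before this step. A strand has two ends, so
$|T\cap S|\le2q$ and $|G|\ge\frac34|T|$. An unpinned loop that receives $j$ new
pins yields $j$ returning strands. A strand that receives $j\ge1$ new pins
yields $j-1$ returning strands, and it may itself have been returning. So the
number of returning strands increases by at least $|G|-2q\ge\frac23|G|$.

There are finitely many links and cells, so the procedure stops. It produces a
pin system $\cS$ and a set $D\subset\omega$ such that $\omega\setminus D$ is
settled and has at least $\alpha|S|-2|D|$ returning strands. Either
$\omega\setminus D\in\cG_\cS$, or $|D|\ge\frac\alpha4|S|$. Therefore
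\begin{equation}\label{cover}
\one_\cA(\omega)\le\sum_\cS\sum_{D\subset\omega}
\Bigl(\one_{\cG_\cS}(\omega\setminus D)+\lambda^{|S|-4|D|/\alpha}\Bigr).
\end{equation}
Here $\cS$ ranges over the pin systems that the procedure can produce from some
configuration, and $D$ ranges over disjoint unions of bundles of test sets near
pinned cells of $\cS$.

\emph{The sum over $D$.}
Let $\nu$ be the intensity measure of $\mu$, and let
$\hat\nu=\sum_j\nu^{\otimes j}/j!$, viewed as a measure on finite sets of
links. The Mecke formula \cite[Theorem 4.4]{LP} states that, for $g\ge0$,
\[
\int\sum_{D\subset\omega}g(D,\omega\setminus D)\,\mu(d\omega)
=\iint g(D,\omega)\,\mu(d\omega)\,\hat\nu(dD).
\]
A link changes the number of loops by at most one, so
$\theta^{\ell(\omega)}\le\Theta^{|D|}\theta^{\ell(\omega\setminus D)}$. Put
$\Theta_1=\Theta\lambda^{-4/\alpha}$, which does not depend on $K$. Then
\eqref{cover} and Proposition \ref{prop returns} give
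\[
\PP(\cA)\le\sum_\cS2e^{-3|S|}\int\Theta_1^{|D|}\,\hat\nu(dD),
\]
where the integral is over the sets $D$ that are allowed for $\cS$. The
integral of $\Theta_1^{|D|}$ over the possible flaws of one cell is at most
\[
C\eps\Theta_1+\frac{(C\Theta_1)^{m+1}}{(m+1)!}\le e^{-m}.
\]
Over the bundles of $\cT$ it is thus at most $e^{-m|\cT|}$. By Lemma
\ref{lem trees}(c), its integral over all bundles is at most $|S|$. Disjoint
unions of $j$ bundles then contribute at most $|S|^j/j!$. Hence
\begin{equation}\label{sum systems}
\PP(\cA)\le2\sum_\cS e^{-2|S|}.
\end{equation}

\emph{The sum over $\cS$.}
Each group that is not initial comes from a test set near a cell of an earlier
group, and we attach it to this cell. Give a group $G$ the weight $e^{-2|G|}$,
and write $\#G$ for its number of cells. Let $X_j$ be the supremum over $c$ of
the total weight of the families of groups that descend from $c$ in at most $j$
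generations, including the empty family. Then $X_0=1$ and
\[
X_{j+1}\le\sup_c\,\exp\Bigl(\sum_Ge^{-2|G|}X_j^{\#G}\Bigr),
\]
where $G$ ranges over the groups that can be attached to $c$. If $G$ comes from
a $k$-tree, then $|G|\ge\frac3{16}K^d2^k$, so
$e^{-2|G|}e^{\#G}\le e^{-m2^k/4}$. By Lemma \ref{lem trees}(c) and induction,
$X_j\le e$ for all $j$. The sum in \eqref{sum systems} is therefore at most
$e^{-2|S_0|}e^{|S_0|}$, which proves \eqref{PA}.
\end{proof}

\subsection{Rarity of returning strands}

We now fix $\cS$ and turn to Proposition \ref{prop returns}. Let $\PP_S$ be the
loop measure in which only the unpinned loops receive the weight $\theta$. At
most $|S|$ loops are pinned, so
\begin{equation}\label{change}
\PP\le\Theta^{|S|}\,\PP_S.
\end{equation}
We extend $\PP_S$ by giving each strand an independent uniform orientation. A
strand then leads from one of its ends, the \emph{source}, to the other, the
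\emph{sink}.

We first isolate a part of the randomness of $\omega$. For each pair of
distinct sites $x,y$ at distance at most $4K$, fix a shortest path
$e_1,\dots,e_l$ between them. Let $E_{xy}$ be the set of edges with an endpoint
on this path. It meets fewer than $\chi$ other such sets. We can therefore
colour the pairs with $\chi$ colours, so that pairs of equal colour have
disjoint sets $E_{xy}$. Divide each period into $m+1$ equal \emph{rounds}, and
each round into $\chi$ equal \emph{slots}, one for each colour. A \emph{block}
is the product of a set $E_{xy}$ and a slot of its colour. The blocks are
disjoint.

A block is a \emph{switch} if it is either empty, or contains exactly $2l-1$
links, which are crosses on $e_1,\dots,e_l,e_{l-1},\dots,e_1$ in this order. In
the second case the switch is \emph{active}. It then exchanges the lines at $x$
and $y$, and brings all other lines back to their sites. Under $\mu$, condition
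on the set of switches and on all links outside them. The switches are then
active independently, with odds $(u\sigma)^{2l-1}/(2l-1)!$, where
$\sigma\in[K^{-C},1]$ is the length of a slot. As $l\le4dK$, their
probabilities of being active lie in $[\delta,\frac12]$, with
\begin{equation}\label{delta}
\delta=e^{-CK\log K}.
\end{equation}

In each switch, erase the links and remove the vertical segments at $x$ and
$y$. This leaves four \emph{legs}, whose pairing is the state of the switch.
Cut also at the pins. The resulting pieces of loops are called \emph{arcs}.
They do not depend on the states of the switches.

We explore the configuration as follows. At the start we reveal the set of
switches, the links outside them, the unpinned loops (as sequences of arcs),
and the orientations of all other arcs. We then reveal strands one at a time.
Each time, we follow a source that is chosen using the information revealed so
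far.

At any stage, the arcs of the unrevealed strands are called \emph{remaining}.
A switch is \emph{free} if its four legs are remaining and all have the same
vertical direction. The state of any other switch is known: either a revealed
line passes through it, or only one pairing agrees with the orientations.

Define a matrix $p$ on the remaining arcs. Let $p(a,b)$ be the probability
that $b$ follows $a$ when the free switches are sampled independently, with the
probabilities above. Each nonzero entry is at least $\delta$. We identify an
end with the arc that contains it. The rows of $p$ sum to one, except that the
rows of sinks vanish. The columns sum to one, except that the columns of
sources vanish. The next lemma adapts the determinant identity of \cite{OAI}
to oriented strands.

\begin{lemma}\label{lem markov}
At each stage of the exploration, $1-p$ is invertible. Under $\PP_S$, the
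conditional probability that the strand from a remaining source $a$ leads to
the sink $b$ is $(1-p)^{-1}(a,b)$.
\end{lemma}

\begin{proof}
Given states of the free switches, let $U(a,b)=1$ if $b$ follows $a$, and
$U(a,b)=0$ otherwise. Then $U$ splits the remaining arcs into cycles, and
chains from sources to sinks. The states agree with the revealed information if
and only if there is no cycle. All such states give the same number of unpinned
loops and the same number of strands. Their conditional law is therefore the
product law, conditioned on the absence of cycles.

The matrix $1-U$ is block diagonal. The block of a chain has determinant one,
and the block of a cycle has determinant zero. So, for a source $a$ and a sink
$b$,
\[
\det(1-U)=\one\{\text{no cycle}\},\qquad
\adj(1-U)(a,b)=\one\{\text{no cycle, and $a$ leads to $b$}\}.
\]
Changing one switch changes $U$ by a fixed matrix of rank one. Hence every
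minor of $1-U$ is affine in the state of each switch, and its expectation under
the product law is the corresponding minor of $1-p$. The lemma follows from
Cramer's rule.
\end{proof}

For $G\in\cS$, let $f_G(a)$ be the probability that the Markov chain $p$,
started at $a$, reaches a sink that belongs to $G$. Then $\sum_Gf_G=1$. If $i$
is a remaining source in the group $G(i)$, Lemma \ref{lem markov} shows that
\[
\varphi(i)=f_{G(i)}(i)
\]
is the conditional probability that its strand is returning.

Revealing strands removes arcs from the chain. In order to keep enough of them,
we \emph{mark} some strands, and reveal only marked ones. Given the
orientations and the marks, call a cell \emph{mixed} if, for each of the two
vertical directions, more than $4m$ of its points lie on unmarked strands that
have this direction there. A pinned cell is \emph{regular} if every test set
near it contains a mixed cell. The following bound is deterministic.

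\begin{proposition}\label{prop escape}
Let $\omega$ be settled, with any orientations and marks, and suppose that all
revealed strands are marked. Then
\[
\sum_i\varphi(i)\le\frac{5|S|}M,
\]
where the sum is over the remaining sources at pins of regular cells.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop returns}]
Fix $\omega\in\cG_\cS$. Orient the strands at random, and mark them
independently with probability $\frac12$. Let $\cT$ be a test set near a pinned
cell. By (S2), we can choose $q\ge K^d|\cT|/8$ of its points that lie on
distinct strands. Suppose that a direction is prescribed for each cell of
$\cT$. The number $Y$ of chosen points whose strand is unmarked and has the
prescribed direction is then binomial with parameters $q$ and $\frac14$, so
$\EE\,2^{-Y}=(\frac78)^q$. If no cell of $\cT$ is mixed, then $Y\le4m|\cT|$ for
some prescription. The probability of this is at most
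\[
2^{|\cT|}\,2^{4m|\cT|}\,(\tfrac78)^{K^d|\cT|/8}\le e^{-m|\cT|}.
\]
By Lemma \ref{lem trees}(c), each pinned cell is regular with probability at
least $1-e^{-m/5}$.

Let $I_*$ be the set of sources that belong to marked returning strands and to
pins of regular cells. We have $|I_*|\le|S|$, and its expectation is at least
$\frac\alpha4|S|-2e^{-m/5}|S|\ge\frac\alpha5|S|$. So
$|I_*|\ge\frac\alpha{10}|S|$ with probability at least $\frac\alpha{10}$.

For a set $I$ of ends, let $\cG(I)$ be the event, for oriented configurations,
that $\omega$ is settled and that $I_*=I$ for some choice of marks. We have
shown that
\begin{equation}\label{union I}
\PP_S(\cG_\cS)\le\frac{10}\alpha\sum_{|I|\ge\alpha|S|/10}\PP_S(\cG(I)).
\end{equation}

Fix such a set $I$, and explore as follows. As long as $I$ contains a remaining
source $i$ with $\varphi(i)\le\eta$, reveal the strand of the first such
source, in some fixed order, and then recompute $\varphi$. Each step finds a
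returning strand with conditional probability at most $\eta$.

On $\cG(I)$, every step finds a returning strand, and only marked strands are
revealed. When the exploration stops, all remaining elements of $I$ have
$\varphi>\eta$. By Proposition \ref{prop escape} their number is at most
$5|S|/(M\eta)\le\frac\alpha{20}|S|$. There were thus at least
$\frac\alpha{20}|S|$ steps, and $\PP_S(\cG(I))\le\eta^{\alpha|S|/20}$.

There are at most $4^{|S|}$ sets $I$. By \eqref{union I} and the choice of
$\eta$, we get $\PP_S(\cG_\cS)\le\lambda^{|S|}$. The claim follows from
\eqref{change}.
\end{proof}

\subsection{Escape of the Markov chain}

It remains to prove Proposition \ref{prop escape}, and we work under its
assumptions. The function $f_G$ has energy of order $|G|$. We will deduce that
its values at most sources of $G$ cannot be much larger than its average over
the torus. These averages sum to one over the groups, and no group carries a
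large share of the pins.

Fix $G$ and write $f=f_G$. Its energy is
\[
\cE=\sum_{a,b}p(a,b)\bigl(f(a)-f(b)\bigr)^2
+\sum_{a\text{ source}}f(a)^2+\sum_{a\text{ sink}}f(a)^2.
\]
We have $pf=f$ except at sinks. Expanding the square and using the row and
column sums of $p$, we find that the first sum equals
$\sum_{\text{sinks}}f^2-\sum_{\text{sources}}f^2$. Hence
\begin{equation}\label{energy}
\cE\le4|G|.
\end{equation}
Each term of $\cE$ belongs to a switch or to a pin. We assign it to the cell of
that pin, or to a cell containing one of the two segments removed from that
switch. For a set $B$ of cells, $\cE(B)$ denotes the sum of the terms assigned
to $B$.

A cell is \emph{good} if it is calm and mixed, and \emph{bad} otherwise. Fix a
vertical direction. In a good cell $c$, at most $2m$ sites of the box are
touched by links during the period. So we can choose a \emph{reference site}
$x(c)$ in the box which is untouched, and which carries an unmarked strand with
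the fixed direction. The choice does not depend on $G$. Let $F(c)$ be the value
of $f$ on the arc just above the point of $c$ at $x(c)$. Put $\Gamma=CW/\delta$
with a large enough $C$.

\begin{lemma}\label{lem local}\hfill
\begin{itemize}
\item[(a)] Let $c$ be good, and let $x$ be within distance $4K$ of $x(c)$.
Suppose that, during some round of the period of $c$, no link touches $x$, the
site $x$ carries an unrevealed strand with the fixed direction, and (if
$x\ne x(c)$) the block of $\{x,x(c)\}$ is empty. Then every arc $a$ that passes
along $x$ in this round satisfies $|f(a)-F(c)|^2\le\Gamma\,\cE(B_{10}(c))$.
\item[(b)] If $c,c'$ are adjacent good cells, then
$|F(c)-F(c')|^2\le C\Gamma\,\cE(B_{11}(c))$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), the block of $\{x,x(c)\}$ is a free switch. So $a$ is joined to the arc
that defines $F(c)$ by going along $x$, through this switch, and along $x(c)$.
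A period has fewer than $W$ slots. This route therefore uses at most $CW$
nonzero entries of $p$, in one direction or the other, and each is at least
$\delta$. The Cauchy--Schwarz inequality gives (a).

For (b), observe that a calm cell has an \emph{empty round}, in which its
surroundings contain no link. If $c$ and $c'$ are in the same layer, use an
empty round of $c$ to join the two reference sites as in (a).

Now let $c=(z,t)$ and $c'=(z,t+1)$. At most $4m$ sites of the box are touched
by links during the two periods. Since $c$ is mixed, some untouched site $x$
carries an unmarked strand with the fixed direction during the first period. If
$c'$ is not pinned, this strand runs along $x$ during both periods. We join it
to $x(c)$ in an empty round of $c$, and to $x(c')$ in an empty round of $c'$.

If $c'$ is pinned, then $F(c')$ is the value of $f$ at an end, and the line
along $x(c)$ also leads to an end at a pin of $c'$. The squares of these two
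values are terms of $\cE$. So $F(c)^2$ and $F(c')^2$ are both at most
$C\Gamma\,\cE(B_{11}(c))$.
\end{proof}

Let $\cD(B)$ be the sum of $|F(c)-F(c')|^2$ over adjacent good cells of $B$.
By Lemma \ref{lem local}(b),
\begin{equation}\label{DE}
\cD(B_r(c))\le C\Gamma\,\cE(B_{2r}(c))\qquad\text{for }r\ge R.
\end{equation}
We write $\av_B$ for the average over $B$. If $B$ is a product of intervals and
cycles of lengths at most $Cr$, the elementary Poincar\'e inequality reads
\begin{equation}\label{poincare}
\av_B|g-\av_Bg|\le\frac{Cr}{|B|}\sum_{c,c'\in B\text{ adjacent}}|g(c)-g(c')|.
\end{equation}

If $c$ is regular, then all cells of $B_{100R}(c)$ are good, since each of them
is by itself a test set near $c$. The next lemma is the step that needs the
absence of double bars.

\begin{lemma}\label{lem start}
Let $i$ be a remaining source in $G$, with the fixed direction, at a pin of a
regular cell $c$. Then
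\[
f(i)\le\av_{B_R(c)}F+R^{-1/5}\bigl(\Gamma\,\cE(B_{2R}(c))\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $f(i)>0$. Since $pf=f$ except at sinks, there are arcs
$i=a_0,a_1,\dots$ with $p(a_j,a_{j+1})>0$ and $f(a_{j+1})\ge f(a_j)$. The
sequence can stop only at a sink of $G$.

Follow the curve formed by these arcs. If it enters a period in a calm cell,
then during this period it meets no double bar, at most $m$ links, and at most
one switch in each slot. It thus keeps its direction, and it moves a distance
at most $m+4K(m+1)\chi\le W/2$. As $nW\le R$, it keeps its direction and stays
in $B_R(c)$ for $n$ periods. It cannot stop earlier, because all pins of $G$
have the same time and $n<N'$.

In the $j$th of these periods, take an empty round of the cell in which the
curve entered the period. Let $x$ be the site of the curve as it enters this
round, and let $c_j$ be the cell of this period that contains $x$. Lemma
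\ref{lem local}(a) applies to $c_j$ and $x$, so
\begin{equation}\label{each layer}
f(i)\le F(c_j)+\bigl(\Gamma\,\cE(B_{10}(c_j))\bigr)^{1/2}.
\end{equation}

Let $V_j$ be the intersection of $B_R(c)$ with the layer of $c_j$. Join $c_j$
to $V_j$ by at most $C\log R$ nested $d$-dimensional cubes, whose sides at most
double at each step. By \eqref{poincare} and the Cauchy--Schwarz inequality,
the averages of $F$ over consecutive cubes of side about $s$ differ by at most
$Cs^{1-d/2}\cD(V_j)^{1/2}$. Since $d\ge2$,
\[
|F(c_j)-\av_{V_j}F|\le C(\log R)\,\cD(V_j)^{1/2}.
\]
Summing the differences of $F$ along vertical lines, we also get
\[
|\av_{V_j}F-\av_{B_R(c)}F|\le CR^{-d}R^{(d+1)/2}\,\cD(B_R(c))^{1/2}
\le CR^{-1/2}\,\cD(B_R(c))^{1/2}.
\]
Insert these bounds in \eqref{each layer}, and average over $j=1,\dots,n$. The
$n$ layers are distinct. So the Cauchy--Schwarz inequality and \eqref{DE} give
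the claim with $C(\log R)\,n^{-1/2}$ in place of $R^{-1/5}$. This suffices, as
$n^{-1/2}=R^{-1/4}$.
\end{proof}

Beyond distance $R$ there may be bad cells, and we have to go around them. We
use the following fact \cite[Lemma 2.23]{Kes}; see also \cite{Tim}. Let
$X\subset\ZZ^d$ be finite and $*$-connected, with $d\ge2$. Say that $X$
\emph{surrounds} $z$ if every path from $z$ to infinity meets $X$. The
\emph{exterior boundary} of $X$ consists of the sites at distance one from $X$
that $X$ does not surround. Then any two sites of the exterior boundary are
joined by a path within it.

\begin{lemma}\label{lem detour}
Suppose that there is a regular cell. Then there is a map $o$ from cells to
good cells, not depending on $G$, with the following properties for every
regular cell $c$. It is the identity on $B_R(c)$. If $R\le r\le2N^{1.1}$ and
$c_1,c_2\in B_r(c)$ are adjacent, then $o(c_1)$ and $o(c_2)$ are joined by a
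path of good cells within distance $Cr^{1/A}$ of $c_1$.
\end{lemma}

\begin{proof}
Let $Y_t$ be the set of $z$ such that $(z,t)$ is bad. Let $c$ be regular and
$R\le r\le10N^{1.1}$. We claim that
\begin{equation}\label{components}
\begin{gathered}
\text{if $(z,t)\in B_r(c)$ and $z\in Y_t\cup Y_{t+1}$, then the $*$-component}\\
\text{of $z$ in $Y_t\cup Y_{t+1}$ has diameter at most $Cr^{1/A}$.}
\end{gathered}
\end{equation}
Let $k$ be minimal with $R\rho_k^A\ge r+1$. If $k=0$, there is no such $z$.
Otherwise $\rho_k\le2^{10}r^{1/A}$, and in particular $k\le k_*$. A component
of diameter at least $2\rho_k$ would contain a $k$-tree with root $z$, by Lemma
\ref{lem trees}(b). Each element of this tree is bad in one of two layers, for
one of two reasons. A quarter of the elements would thus form a test set near
$c$ with no calm cell, or with no mixed cell. This contradicts (S1) or the
regularity of $c$, and \eqref{components} follows.

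Taking $r=N^{1.1}$, we see that all components have diameter much smaller than
$N$. So we can lift them to finite subsets of $\ZZ^d$. A component of diameter
$s$ that surrounds $z$ lies within distance $s$ of $z$. If $(z,t)\in B_r(c)$,
then \eqref{components} gives $s\le C(r+s)^{1/A}$, and hence $s\le Cr^{1/A}$.
The same bounds hold for the components of $Y_t$. We need two observations, in
which $Y$ stands for $Y_t$ or $Y_t\cup Y_{t+1}$. Call a site \emph{open} for
$Y$ if no component of $Y$ surrounds it.

First, there is an open site within distance $Cr^{1/A}$ of $z$. Suppose that
$z$ is not open. Among the components that surround it, let $X$ reach furthest
in the first coordinate, and let $z'$ be the next site beyond an extreme site
of $X$. Then $X$ does not surround $z'$. The sites of $X\cup\{z'\}$ are joined
by paths that avoid all other components. So another component surrounding $z'$
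would surround $X$, and hence $z$, while reaching further than $X$. Thus $z'$
is open.

Second, a path between two open sites can be changed into one that avoids $Y$.
Indeed, if it meets a component $X$, then its sites just before the first visit
and just after the last visit belong to the exterior boundary of $X$. We join
them within this boundary, which is disjoint from $Y$, and repeat.

Let $o(z,t)=(z',t)$, where $z'$ is a nearest site to $z$ that is open for
$Y_t$. This is the identity on $B_R(c)$, because $B_{100R}(c)$ has no bad cell.
If $c_1$ and $c_2$ are in the same layer, apply the second observation to a
shortest path from $o(c_1)$ to $o(c_2)$. If $c_1=(z,t)$ and $c_2=(z,t+1)$, take
$z''$ within distance $Cr^{1/A}$ of $z$ that is open for $Y_t\cup Y_{t+1}$. It
is open for both $Y_t$ and $Y_{t+1}$. We go from $o(c_1)$ to $(z'',t)$, then to
$(z'',t+1)$, and then to $o(c_2)$.
\end{proof}

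\begin{proof}[Proof of Proposition \ref{prop escape}]
We may assume that there is a regular cell. Let $\tilde F=F\circ o$, and let
$\bar F_G$ be its average over all cells. Since $\sum_Gf_G=1$, we have
\begin{equation}\label{sum one}
\sum_{G\in\cS}\bar F_G=1.
\end{equation}

Let $c$ be regular, write $B_r=B_r(c)$, and let $R\le r\le N^{1.1}$. We may
take the paths of Lemma \ref{lem detour} to be self-avoiding. A given step is
then used at most $Cr^{(d+1)/A}=Cr^{1/10}$ times by the paths for adjacent
pairs in $B_{2r}$. Using \eqref{poincare} and the Cauchy--Schwarz inequality,
and then \eqref{volume} and \eqref{DE}, we obtain
\[
|\av_{B_r}\tilde F-\av_{B_{2r}}\tilde F|
\le\frac{Cr^{11/10}}{|B_r|^{1/2}}\,\cD(B_{4r})^{1/2}
\le Cr^{-1/5}\bigl(\Gamma\,\cE(B_{8r})\bigr)^{1/2}.
\]
Sum over $r=R,2R,4R,\dots$, until the ball is the whole torus. With Lemma
\ref{lem start}, this shows that each source $i$ as in that lemma satisfies
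\[
f_G(i)\le\bar F_G+C\Gamma^{1/2}\sum_rr^{-1/5}\,\cE(B_{8r}(c))^{1/2}.
\]

We now sum over these sources. There are at most $|G|$ of them, and at most
$CK^d$ for each cell. By Lemma \ref{lem trees}(a), any given cell belongs to
$B_{8r}(c)$ for at most $Cr^{1/10}$ cells $c$ of $G$. So the Cauchy--Schwarz
inequality and \eqref{energy} give
\[
\sum_if_G(i)\le|G|\,\bar F_G+C(\Gamma K^d)^{1/2}|G|\sum_rr^{-1/5+1/20}
\le|G|\,\bar F_G+\frac{|G|}{2M}.
\]
The last step holds because $\Gamma\le e^{CK\log K}$ by \eqref{delta}, whereas
$R\ge\exp(K^{5/4})$. By \eqref{small groups} and \eqref{sum one}, the sum of the
right-hand side over $G\in\cS$ is at most $\frac52|S|/M$. Adding the two
directions gives the claim.
\end{proof}

\section{Symmetry breaking in the quantum systems}\label{sec quantum}

A weak field suffices to give all long loops the same colour, because there are
few of them.

\begin{proof}[Proof of Theorem \ref{thm quantum}]
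Expand $e^{-\beta H_h}$ in the operators $T_{xy}$ and $Q_{xy}$ of \eqref{ham},
as in \cite{Uel}. In the product basis their matrix elements are $0$ or $1$,
and they force the basis label to be constant along each loop. Writing
$|\gamma|$ for the vertical length of a loop, we get
\[
\Xi(h):=\Tr e^{-\beta H_h}
=\int\prod_\gamma\bigl(\theta-1+e^{h|\gamma|}\bigr)\,\mu(d\omega).
\]

Let $h>0$, and let $\beta$ and $L$ be as in Theorem \ref{thm loops}. Call a
loop long if its diameter is at least $\kappa L$. Let $V$ be the total length of
the long loops, and $q$ their number. Bound the factor of a long loop from below
by $e^{h|\gamma|}$, and all other factors by $\theta$. Jensen's inequality gives
\[
\log\frac{\Xi(h)}{\Xi(0)}\ge\log\EE\bigl[e^{hV}\theta^{-q}\bigr]
\ge h\,\EE V-(\log\theta)\,\EE q.
\]
Theorem \ref{thm loops} and translation invariance give
$\EE V\ge(1-\alpha)\beta L^d$. A long loop makes at least $\kappa L$ jumps, and
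each link is used twice, so $q\le2|\omega|/(\kappa L)$. By the Mecke formula,
$\EE|\omega|\le\theta d\beta L^d$. Hence, with $C'$ depending only on $d$,
$\theta$ and $\kappa$,
\begin{equation}\label{pressure}
\frac1{\beta L^d}\log\frac{\Xi(h)}{\Xi(0)}\ge(1-\alpha)h-\frac{C'}L.
\end{equation}
The left-hand side is convex in $h$, it vanishes at $h=0$, and its derivative
is $\langle\Pi_0\rangle_{L,\beta,h}$. Therefore
$\langle\Pi_0\rangle_{L,\beta,h}\ge1-\alpha-C'/(hL)$. This proves the claim for
$d\ge3$ and $\beta_0\le\beta<\infty$.

Finally, let $d\ge2$, and let $E(h)$ be the lowest eigenvalue of $H_h$. We have
$0\le\log\Xi(h)+\beta E(h)\le L^d\log\theta$. Taking $\beta=L$ in
\eqref{pressure}, we obtain
\[
L^{-d}\bigl(E(0)-E(h)\bigr)\ge(1-\alpha)h-\frac{C'+\log\theta}L.
\]
By the variational principle, the left-hand side is at most
$h\langle\Pi_0\rangle_{L,\infty,h}$. Letting $L\to\infty$ completes the proof.
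\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman, B. Nachtergaele,
\emph{Geometric aspects of quantum spin states},
Comm. Math. Phys. 164 (1994).

\bibitem{Ang} O. Angel,
\emph{Random infinite permutations and the cyclic time random walk},
Discrete Math. Theor. Comput. Sci. Proc. AC (2003).

\bibitem{BBBU} A. Barp, E.G. Barp, F.-X. Briol, D. Ueltschi,
\emph{A numerical study of the 3D random interchange and random loop models},
J. Phys. A 48 (2015).

\bibitem{BELR} V. Betz, J. Ehlert, B. Lees, L. Roth,
\emph{Sharp phase transition for random loop models on trees},
Electron. J. Probab. 26 (2021).

\bibitem{BKLM} J.E. Bj\"ornberg, M. Kotowski, B. Lees, P. Mi\l o\'s,
\emph{The interchange process with reversals on the complete graph},
Electron. J. Probab. 24 (2019).

\bibitem{BU} J.E. Bj\"ornberg, D. Ueltschi,
\emph{Critical parameter of random loop model on trees}, arXiv:1608.08473.

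\bibitem{DLS} F.J. Dyson, E.H. Lieb, B. Simon,
\emph{Phase transitions in quantum spin systems with isotropic and
nonisotropic interactions}, J. Stat. Phys. 18 (1978).

\bibitem{ES} D. Elboim, A. Sly,
\emph{Infinite cycles in the interchange process in five dimensions},
arXiv:2211.17023.

\bibitem{Ham} A. Hammond,
\emph{Sharp phase transition in the random stirring model on trees},
Probab. Theory Related Fields 161 (2015).

\bibitem{HH} A. Hammond, M. Hegde,
\emph{Critical point for infinite cycles in a random loop model on trees},
Ann. Appl. Probab. 29 (2019).

\bibitem{HK} K. Harada, N. Kawashima,
\emph{Quadrupolar order in isotropic Heisenberg models with biquadratic
interaction}, Phys. Rev. B 65 (2002).

\bibitem{Har} T.E. Harris,
\emph{Nearest-neighbor Markov interaction processes on multidimensional
lattices}, Adv. Math. 9 (1972).

\bibitem{KLS} T. Kennedy, E.H. Lieb, B.S. Shastry,
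\emph{Existence of N\'eel order in some spin-$\frac12$ Heisenberg
antiferromagnets}, J. Stat. Phys. 53 (1988).

\bibitem{Kes} H. Kesten,
\emph{Aspects of first passage percolation},
Lecture Notes in Math. 1180, Springer (1986).

\bibitem{Kli1} A. Klippel,
\emph{Macroscopic loops in the random loop model on sparse random graphs},
arXiv:2604.20514.

\bibitem{Kli2} A. Klippel,
\emph{Infinite cycles and the Poisson--Dirichlet law for random interchange},
arXiv:2612.42698.

\bibitem{LP} G. Last, M. Penrose,
\emph{Lectures on the Poisson Process}, Cambridge University Press (2017).

\bibitem{OAI} OpenAI,
\emph{Spontaneous magnetization in the quantum Heisenberg ferromagnet},
preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem{Rath} B. R\'ath,
\emph{A short proof of the phase transition for the vacant set of random
interlacements}, Electron. Commun. Probab. 20 (2015).

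\bibitem{Tim} \'A. Tim\'ar,
\emph{Boundary-connectivity via graph theory},
Proc. Amer. Math. Soc. 141 (2013).

\bibitem{Toth} B. T\'oth,
\emph{Improved lower bound on the thermodynamic pressure of the spin $1/2$
Heisenberg ferromagnet}, Lett. Math. Phys. 28 (1993).

\bibitem{Uel} D. Ueltschi,
\emph{Random loop representations for quantum spin systems},
J. Math. Phys. 54 (2013).

\end{thebibliography}

\end{document}
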